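\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\mathrm{up}}
\newcommand{\low}{\mathrm{low}}

\begin{document}

\title{A tight asymptotic bound on the MMS gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n$ agents with additive valuations over indivisible goods, let $\delta_n$ be the largest fraction of her maximin share that some agent can be forced to lose. Feige, Sapir and Tauber proved that $\delta_n\ge 1/n^4$ for $n\ge 3$, and asked whether $\delta_n$ tends to~0. Recent work placed $\delta_n$ between $\Omega(1/\log n)$ and $O(\log\log n/\sqrt{\log n})$. We prove that every instance has an allocation that gives each agent a $1-O(1/\log n)$ fraction of her maximin share. Hence $\delta_n=\Theta(1/\log n)$.

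For chores we bound the gap by $O((\log\log n)^2/\log n)$, which is optimal up to the factor $(\log\log n)^2$. The previous bound was $O((\log\log n/\log n)^{1/24})$.
\end{abstract}

\section{Introduction}

A set of $m$ indivisible goods is to be divided among $n$ agents with nonnegative additive valuations. The {\em maximin share} (MMS) of an agent is the value that she can secure by splitting the goods into $n$ bundles and taking the worst one. Kurokawa, Procaccia and Wang~\cite{KPW18} discovered that it may be impossible to give all agents their MMS at once.

Feige, Sapir and Tauber~\cite{FST21} studied how large the shortfall can be. Let $\delta_n$, the {\em MMS gap}, be the supremum of those $\delta$ for which some instance with $n$ agents has no allocation giving everyone more than a $1-\delta$ fraction of her (positive) MMS. They showed that $\delta_3\ge\frac1{40}$ and that $\delta_n\ge\frac1{n^4}$ for $n\ge4$, and left the behavior of $\delta_n$ for large $n$ open. We determine it up to a constant factor.

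\subsection{Our results}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every instance with $n\ge2$ additive agents and any number of goods has an allocation in which each agent gets at least a $1-\frac{C}{\ln n}$ fraction of her MMS.
\end{theorem}

Feige and Grinberg~\cite{FG26c} constructed, for all sufficiently large $n$, instances with integer values and maximin shares at most $96\log_2 n$ that have no MMS allocation. Theorem~\ref{thm:main} shows that the gap of these examples is optimal up to a constant factor.

\begin{corollary}
$\delta_n=\Theta(1/\log n)$.
\end{corollary}

It also gives a threshold for exact fairness. If all values are integers and every MMS is smaller than $(\ln n)/C$, then every agent loses less than~1, and so an MMS allocation exists. By~\cite{FG26c}, the order $\log n$ is best possible here as well.

For chores, the gap is again $\Omega(1/\log n)$~\cite{FG26c}. We nearly match this bound.

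\begin{theorem}\label{thm:chores}
Every instance with $n\ge 3$ agents and additive costs has an allocation of all chores in which the cost of each agent is at most $1+O\big(\frac{(\log\log n)^2}{\log n}\big)$ times her MMS.
\end{theorem}

To lose only $O(1/T)$ with $T=\Theta(\log n)$, every pigeonhole argument in the proof of Theorem~\ref{thm:main} must involve only $\exp(O(T))$ possibilities. This rules out the usual rounding to $T\log T$ values, and it rules out recording where the value of an agent changes. The proof has four steps.
\begin{enumerate}
\item A linear program yields either the allocation, or prices under which most MMS bundles are nearly cheapest (Section~\ref{sec:prices}).
\item The prices imply that most agents can round their values so that only $O(T\sqrt x)$ distinct values are below $x$, with few bundles excepted (Section~\ref{sec:simple}).
\item We mix the partitions of several agents into one reference partition, each bundle of which is acceptable to many agents (Section~\ref{sec:popular}).
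\item Most agents exchange reference bundles for bundles of their own, in blocks of size $\exp(O(T))$. The others receive reference bundles (Section~\ref{sec:final}).
\end{enumerate}
The main new ingredients are steps 2 and~3.

\subsection{Related work}

The maximin share is due to Budish~\cite{Budish11}. For goods, a $\frac79$ fraction of the MMS can be guaranteed for every $n$~\cite{HZ25}. Ezra and Garbuz~\cite{EG26a} showed that $\delta_4\ge\frac1{21}$ and that $\delta_n=\Omega(1/\log^2n)$. The latter bound was improved to $\Omega(1/\log n)$ in~\cite{FG26c}.

That $\delta_n$ tends to~0 was proved independently by Feige and Grinberg~\cite{FG26b} and by Lin, Liu, Tao, Wu and Zhang~\cite{LLTWZ26}. The first paper gives the rate $O(\log\log n/\sqrt{\log n})$. The second gives $O((\log\log n/\log n)^{1/8})$ for goods and $O((\log\log n/\log n)^{1/24})$ for chores. A revision of~\cite{FG26b} with stronger bounds is announced in~\cite{FG26c}. We have not seen that revision.

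We use several ideas from this line of work. Requests in ordered instances appear in~\cite{EG26b,FG26a,LLTWZ26}. Section~\ref{sec:prices} adapts the dichotomy between slack and dual prices as presented in~\cite{LLTWZ26}, with the rounding procedure of~\cite{FG26a}. Intervals of items among which most agents are indifferent appear in both~\cite{FG26b} and~\cite{LLTWZ26}. Exchanging small blocks of bundles, and serving the agents that are left over by an averaging argument, are ideas of~\cite{FG26b}.

Other tools come from outside fair division. We bound the size of blocks by the Steinitz lemma, as in integer programming~\cite{EW20}, and the number of distinct bundles by the argument of Eisenbrand and Shmonin~\cite{ES06}. Lemma~\ref{lem:spread} is a weighted version of the passage to a spread subfamily used for sunflowers~\cite{ALWZ21}. Lemma~\ref{lem:intervals} is related to the laminar partitions of~\cite{CS23}.

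\subsection{Preliminaries}

The set of items is $M=\{1,\dots,m\}$, and $v_i$ is the valuation of agent $i$. Her MMS is the maximum of $\min_k v_i(B_k)$ over all partitions $(B_1,\dots,B_n)$ of $M$. An instance is {\em ordered} if $v_i(1)\ge\dots\ge v_i(m)$ for all $i$. It is {\em normalized} if every agent has a partition into $n$ bundles of value exactly~1. We fix one such partition and call it {\em her partition}. The following facts are standard.

\begin{proposition}\label{pro:basic}
\begin{enumerate}
\item (Dealing.) If items of value at most $\delta$ are dealt cyclically into packs, in nonincreasing order of value, then the value of each pack is within $\delta$ of the average.
\item (Cutting.) A sequence of objects of value at most $\delta$ each, and of total value at least $a_1+\dots+a_k$, contains disjoint runs of values at least $a_1-\delta,\dots,a_k-\delta$.
\item (Bag filling.) If each of $k$ agents values a set at $2k$ or more, and every item at most at~1, then each can get a part of the set of value at least~1.
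\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the packs have nonincreasing values, and the last is worth at least as much as the first without its first item. For (2), take in turn the longest remaining prefix of value at most $a_1,a_2,\dots$. For (3), fill a bag until some unserved agent values it at~1 or more, give it to her, and repeat. Each bag is worth less than~2 to every unserved agent.
\end{proof}

\begin{proposition}
It suffices to prove Theorem~\ref{thm:main} for ordered normalized instances with $m\le2n^2$.
\end{proposition}

\begin{proof}
An agent whose MMS is~0 may be given the valuation of an agent whose MMS is positive. We normalize by scaling and lowering values. Bouveret and Lema\^{\i}tre~\cite{BL16} showed that one may then sort the values of each agent: every allocation of the sorted instance yields an allocation of the original one that is as good for every agent. Now items beyond the first $n^2$ are worth at most $1/n$. Deal them into $n^2$ packs, each worth at most $2/n$, and regard each pack as an item. By cutting, every MMS is still at least $1-2/n$. Normalize and sort again.
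\end{proof}

\paragraph{Parameters.} Let $T=\lfloor c\ln n\rfloor$ and $\eps=1/T$, for a small constant $c>0$. Constants hidden in $O(\cdot)$ do not depend on $c$. We choose $c$ so that each of the finitely many bounds of the form $\exp(O(T))$ below is at most $n^{0.001}$. By increasing $C$ we may assume that $n$ is sufficiently large, and in particular that $\ln n\le T^2$.

\paragraph{Requests.} A {\em request} is a multiset of items. Its value is computed with multiplicities. A bundle or a request is {\em acceptable} to an agent if she values it at $1-40\eps$ or more. Our goal is to give every agent an acceptable bundle. Replacing an element of a request by an earlier item never lowers its value. The {\em load} at $r$ of a list of requests is the total number of their elements in $\{1,\dots,r\}$.

\paragraph{Counting.} A list of numbers in $(0,1]$ is {\em thin} if for every $x>0$, only $O(T\sqrt x)$ of its entries are at most $x$.

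\begin{proposition}\label{pro:count}
If $x_1,\dots,x_d$ is thin, then at most $\exp(\rho/2+O(T))$ vectors $z\in\mathbb Z^d$ satisfy $\sum_s x_s|z_s|\le\rho$.
\end{proposition}

\begin{proof}
For some constant $A$ we have $d\le AT$, and the $s$th smallest entry is at least $(s/AT)^2$. The number of vectors is at most
\[
e^{\rho/2}\prod_s\sum_{z\in\mathbb Z}e^{-x_s|z|/2}\le e^{\rho/2}\prod_s\frac5{x_s}\le e^{\rho/2}\,5^d\Big(\frac{(AT)^d}{d!}\Big)^2\le e^{\rho/2}\,5^{AT}e^{2AT}.\qedhere
\]
\end{proof}

We use two classical results. The {\em Steinitz lemma}~\cite{GS80} states that for every norm on $\mathbb R^d$, vectors of norm at most~1 that sum to zero can be ordered so that all partial sums have norm at most $d$. {\em Hoeffding's inequality} states that a sum of independent random variables, confined to intervals of lengths $\ell_1,\ell_2,\dots$, deviates from its mean by $a$ or more with probability at most $2\exp(-2a^2/\sum\ell_k^2)$.

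\section{Either an allocation or prices}\label{sec:prices}

Given nonnegative item prices $p$, let $y_i$ be the least price of a request that has at most $n^3$ elements and is acceptable to agent $i$.

\begin{lemma}\label{lem:prices}
Either some allocation gives every agent an acceptable bundle, or there are prices $p(1)\ge\dots\ge p(m)\ge0$ with $p(M)=n$ and $\sum_i(1-y_i)\le T^5$.
\end{lemma}

\begin{proof}
Let each agent $i$ choose a probability distribution $(x_{i,R})_R$ over her acceptable requests of size at most $n^3$, so as to minimize the largest total expected use $\lambda$ of an item. The partitions of the agents show that $\lambda\le1$. By LP duality, $\lambda n=\sum_iy_i$ for some prices with $p(M)=n$.

Suppose that $(1-\lambda)n\le T^5$. Replace each $p(e)$ by $\min_{e'\le e}p(e')$. This leaves every $y_i$ unchanged, because a request may use $e'$ in place of $e$. Scaling the prices back up to total $n$ gives the second alternative.

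Suppose now that $(1-\lambda)n>T^5$. We round a basic optimal solution, which has at most $n+m\le n^3$ positive entries. We maintain that $x\ge0$, that $\sum_Rx_{i,R}\le1$ for each $i$, and that the load weighted by $x$ is at most $\lambda r$ at every $r$.

Let $N$ be the number of fractional entries. If $N\le100\ln n$, set them to~0 and stop. Otherwise lower each of them by $\omega=(100\ln n)/N$, or to~0 if it is smaller than $\omega$. Let $A(r)\le n^6$ be the unweighted load of the entries that remain fractional. The weighted load is now at most $\lambda r-\omega A(r)$. For each integer $k\ge0$, call the first $r$ with $A(r)\ge(1+\omega)^k$ a checkpoint. There are at most $1+(12\ln n)/\omega\le N/4-1$ checkpoints.

Vary the remaining fractional entries subject to nonnegativity and the agent constraints, keeping fixed their sum and the loads at the checkpoints. Move to a vertex of this polytope. An agent whose constraint is tight has either an entry~1 or at least two fractional entries. Hence the new number $N'$ of fractional entries satisfies $N'\le N/4+N'/2$, that is, $N'\le N/2$. Every $r$ with $A(r)>0$ has a checkpoint $r_0\le r$ with $A(r)\le(1+\omega)A(r_0)$. So the load at $r$ grows by at most $A(r)-A(r_0)\le\omega A(r)$, and the invariant is kept.

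There are $O(\log n)$ rounds, and each lowers the sum of all entries by $O(\log n)$. In the end, all but $O(\log^2n)\le T^5/2$ agents have an acceptable request. Sort the elements of these requests, and serve the $k$th one by item $\lceil k/\lambda\rceil$. By the load bound, this item is not later than the element. At least $(1-\lambda)r$ of the first $r$ items remain, for every $r$. So the remaining items are worth at least $(1-\lambda)n>T^5$ to everyone, and bag filling serves the other agents.
\end{proof}

From now on we assume that prices as in Lemma~\ref{lem:prices} are given. The {\em head} consists of the items of price at least $\eps/4$. It is a prefix $\{1,\dots,m_0\}$ with $m_0\le4nT$. The other items form the {\em tail}.

The {\em excess} of a bundle $B$ in the partition of agent $i$ is $p(B)-y_i\ge0$. Her excesses sum to $\Delta_i=n(1-y_i)$, and $\sum_i\Delta_i\le nT^5$. For $0<\theta\le1$, her bundles of excess at least $\theta$ satisfy
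\begin{equation}\label{eq:markov}
\text{number}\le\Delta_i/\theta,\qquad\text{total price}\le2\Delta_i/\theta,\qquad\text{number of head items}\le8T\Delta_i/\theta.
\end{equation}
A bundle of excess less than $\eps/4$ is {\em clean}. Its price is at most~2. Agent $i$ is {\em typical} if $\Delta_i\le T^6$. All but at most $n/T$ agents are typical, and typical agents have $y_i\ge\frac12$.

\begin{lemma}\label{lem:tail}
Suppose that $y_i\ge\frac12$.
\begin{enumerate}
\item If $S\subseteq M$ and $\eps\le v_i(S)\le1$, then $p(S)\ge v_i(S)/4$. In particular, each tail item is worth less than $\eps$ to $i$.
\item In a clean bundle of $i$, each head item is worth at least $\eps$, and the tail items together are worth less than $\eps$.
\item If $i$ is typical, the tail is worth $O(T^7)$ to her.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The request made of $\lceil1/v_i(S)\rceil\le2/v_i(S)$ copies of $S$ is acceptable, so its price is at least~$\frac12$.

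(2) Otherwise the bundle has a subset of value below $2\eps$ and price at least $\eps/4$: either one head item, or a minimal set of tail items of value at least $\eps$. Removing it leaves an acceptable bundle of price below $y_i$.

(3) A clean bundle stays acceptable without its tail items, so their price is at most its excess. With~\eqref{eq:markov}, the tail has price $O(T^7)$. Split it into sets of value in $[\frac12,1]$ and one set of smaller value, and apply~(1).
\end{proof}

Deal the tail into $T^9$ {\em packs}. Each pack is worth at most $2\eps$ to every typical agent. The last pack is the {\em spare pack}.

\section{Simple partitions for typical agents}\label{sec:simple}

This section shows that the partition of a typical agent can be given a short description at a loss of $O(\eps)$.

\begin{lemma}\label{lem:simple}
There is $L=T^{O(\log T)}$ for which the following holds. Every typical agent $i$ has a nonincreasing function $w_i$ on the head with $0\le w_i\le v_i$, and $n$ disjoint bundles, each called {\em regular} or {\em exceptional}, such that:
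\begin{enumerate}
\item The distinct positive values of $w_i$ form a thin list.
\item A regular bundle $B$ consists of at most $T$ head items, all with $w_i>0$. It satisfies $p(B)\le2$ and $1-34\eps\le w_i(B)\le1$.
\item At most $L$ bundles are exceptional, and at most $L$ head items are outside the regular bundles.
\item An exceptional bundle is acceptable to $i$. It is the union of $O(T^{0.9})$ intervals of head items and one run of consecutive packs that avoids the spare pack.
\end{enumerate}
\end{lemma}

Fix a typical agent, and omit the subscript $i$. Let $\Lambda=2\lceil\log_2T\rceil$, and let $\theta_\ell=T^{-4(\Lambda+2-\ell)}$ for $0\le\ell\le\Lambda+1$. The bundles of her partition with excess at least $\theta_0$ are declared exceptional. The other bundles are clean, and their head parts are declared regular. Property~3 follows from~\eqref{eq:markov}. By Lemma~\ref{lem:tail}, a regular bundle is worth more than $1-\eps$, and has at most $T$ items, each worth at least $\eps$.

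\subsection{Few values for regular bundles}

For an item $e$ with $v(e)\ge\eps$, let $\hat v(e)$ be $v(e)$ rounded down to a power of $1-\eps$. Let $V$ be the set of values so obtained, and note that $|V|\le T^2$. For $a\in V$, let $\pi(a)\ge\eps/4$ be the least price of an item with $\hat v(e)=a$. Put $\pi(0)=0$. The function $\pi$ is nondecreasing.

At {\em level} $\ell$, break $V\cup\{0\}$ into {\em zones} by separating two consecutive values whenever their $\pi$ values differ by more than $\theta_\ell$. The value~0 is always a zone by itself. For $a\in V$, let $\up_\ell(a)$ be the largest value in its zone, let $\low_\ell(a)$ be the largest value in the zone just below, and let $g_\ell(a)=\up_\ell(a)-\low_\ell(a)$. Zones merge as $\ell$ grows, so $g_\ell(a)$ is nondecreasing in $\ell$. We apply this notation to items through $\hat v$.

We claim that for every regular bundle $B$, every $e_0\in B$ and every $0\le\ell\le\Lambda$,
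\begin{equation}\label{eq:depth}
\eps+\sum_{e\in B}\big(\up_\ell(e)-\hat v(e)\big)<g_{\ell+1}(e_0).
\end{equation}
Suppose not. Replace each $e\ne e_0$ by the cheapest item of rounded value $\up_\ell(e)$. Replace $e_0$ by the cheapest item of rounded value $\low_{\ell+1}(e_0)$, or by nothing if this value is~0. The rounded value drops by at most $\eps$, so the resulting request is worth at least $1-3\eps$. The first replacements add at most $T|V|\theta_\ell\le T^3\theta_\ell$ to the price, and the last saves more than $\theta_{\ell+1}=T^4\theta_\ell$. The net saving exceeds $\theta_0$, and so the request costs less than $y$. This contradiction proves~\eqref{eq:depth}.

Let $V'\subseteq V$ consist of the values that occur in regular bundles, and let $a\in V'$. By~\eqref{eq:depth}, $\eps<g_\ell(a)\le1$ for $\ell\ge1$. Call a level $\ell\in\{1,\dots,\Lambda\}$ {\em stable} for $a$ if $g_{\ell+1}(a)\le2g_\ell(a)$. At least half of these levels are stable. Define
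\[
\mu(a)=\frac1\Lambda\sum_{\ell\text{ stable for }a}\frac{\up_\ell(a)-a}{g_\ell(a)}.
\]
By~\eqref{eq:depth}, the terms that belong to one level sum to at most~2 over a regular bundle $B$. Hence
\begin{equation}\label{eq:mu}
\sum_{e\in B}\mu(\hat v(e))\le2.
\end{equation}

Call $a\in V'$ {\em critical} if $\mu(a)<\sqrt a/8$. We show that the critical values form a thin list. Say that $a\in V'$ is {\em shallow} at level $\ell\ge1$ if $\up_\ell(a)-a<\frac12\sqrt a\,g_\ell(a)$. A critical value fails to be shallow at fewer than $\Lambda/4$ of its stable levels, so it is shallow at $\Lambda/4$ or more of the levels $1,\dots,\Lambda$. It therefore suffices to show that the values that are shallow at one fixed level form a thin list.

Consider those in $(x/2,x]$, where $x\le1$. Since $g_\ell(a)\le\up_\ell(a)$, they satisfy $\up_\ell(a)<2a\le2x$. The intervals $(\low_\ell,\up_\ell]$ of distinct zones are disjoint. So the widths $g$ of the zones involved sum to at most $2x$, and each exceeds $\eps$. Distinct values of $V$ above $x/2$ differ by at least $\eps x/2$, so a zone of width $g$ has at most $1+g/(\eps\sqrt x)$ shallow values in $(x/2,x]$. The total is at most $2xT+2T\sqrt x\le4T\sqrt x$. Summing over $x,x/2,x/4,\dots$ proves thinness.

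Let $G$ consist of the critical values and the squares $(k/T)^2$ for $1\le k\le T$. This list is thin. Let $w(e)$ be $v(e)$ rounded down to $G\cup\{0\}$. Rounding a value $a\in V'$ in this way loses nothing if $a$ is critical, and otherwise loses at most $2\eps\sqrt a\le16\eps\mu(a)$. By~\eqref{eq:mu}, a regular bundle has $w(B)\ge(1-\eps)^2-32\eps$. This proves properties 1 and~2.

\subsection{Few intervals for exceptional bundles}

\begin{lemma}\label{lem:intervals}
Suppose that $k$ bundles partition an interval of items whose values differ by at most $\eta$. Then the interval has a random repartition in which each bundle is a union of $O(\log2k)$ intervals, has its value confined to a range of length $O(\eta\log2k)$, and loses at most $\eps^2$ in expectation.
\end{lemma}

\begin{proof}
View the items as consecutive unit segments of a real interval $I$, and their values as a function $\psi$ on $I$. Make $\psi$ strictly decreasing by a perturbation that changes every integral by at most $\eps^2/2$. Ignore empty bundles, and let bundle $j$ have length $a_j$ and mean value $\nu_j$. Write $\Psi(a)$ for the integral of $\psi$ over the initial part of $I$ of length $a$. Then
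\begin{equation}\label{eq:major}
\sum_{j\in J}a_j\nu_j\le\Psi\Big(\sum_{j\in J}a_j\Big)\quad\text{for every set $J$ of bundles,}
\end{equation}
with equality for the set of all bundles. Using only this, we recursively divide $I$ so that every bundle keeps its length and its mean.

A single bundle takes all of $I$. If there are more, select a bundle $j$ that has so far been selected the fewest times. For $0\le\tau\le a_j$, there is a unique way to take a prefix and a suffix of $I$ of total length $\tau$ and integral $\tau\nu_j$, and it varies continuously with $\tau$. Indeed, the integral increases strictly with the length of the prefix, and~\eqref{eq:major} for $\{j\}$ and for its complement shows that $\tau\nu_j$ lies between the two extremes. Give these two pieces to $j$, remove them from $I$, and lower $a_j$ by $\tau$. Use the least $\tau$ at which either $a_j$ becomes~0, or~\eqref{eq:major} becomes tight for a nonempty proper subset $J$. In the first case, continue without $j$. In the second, give the initial part of $I$ to $J$ and the rest to the other bundles. Both subproblems satisfy~\eqref{eq:major} (for the second one, apply it to supersets of $J$).

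Let $n_j$ count the selections of $j$. In a subproblem with $k'$ bundles, a selection multiplies $\sum_j2^{n_j}$ by at most $1+1/k'$, and $k'$ decreases along every branch of the recursion. Hence $2^{n_j}\le k\prod_{k'=2}^k(1+1/k')\le k^2$. Each bundle thus gets at most $4\log_2k+1$ real intervals.

We have a fractional assignment of items to bundles with integer totals. By integrality of the transportation polytope, it is the expectation of a random integral assignment with the same totals, which necessarily agrees with it on all integral entries. Each bundle has $O(\log2k)$ fractional items and receives a fixed number of them. The lemma follows.
\end{proof}

We now prove property~4. A {\em class} is a maximal interval of the head on which $w$ is constant. In each class, move the items of exceptional bundles to the front and those of regular bundles to the back, keeping the order within each kind. Exceptional bundles lose no value. Regular bundles keep their $w$-value, and their prices do not rise.

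By thinness, the exceptional head items of value at most $T^{-0.9}$ now form $O(T^{0.55})$ intervals. With $O(T^{0.5})$ more cuts, the values within each interval differ by at most $\eta=T^{-1.4}$. Apply Lemma~\ref{lem:intervals} to these intervals independently, with $k\le L$. The squares of the ranges sum to $O(T^{-2.25}\log^4T)$. By Hoeffding's inequality, a given bundle loses more than $2\eps$ with probability $\exp(-\Omega(T^{0.25}/\log^4T))<1/L$. Fix an outcome in which no bundle does.

Each exceptional bundle keeps at most $\lceil T^{0.9}\rceil$ of its other head items, since that many are already worth~1. Finally, by cutting, replace the tail parts of the exceptional bundles by disjoint runs of packs, and remove the spare pack. This costs each bundle at most $4\eps$, and completes the proof of Lemma~\ref{lem:simple}.

\section{A partition into popular bundles}\label{sec:popular}

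Here we construct the requests from which the reference partition is made.

\begin{lemma}\label{lem:reference}
There are a set $H$ of at least $n^{0.99}$ typical agents, a partition of the head into intervals called {\em cells}, and a list of $n$ requests, such that:
\begin{enumerate}
\item The weights $x_I=\min\{1,p(a')\}$ of the cells $I=(a,a']$ form a thin list. On each cell, $w_i$ is constant for all but at most $n/100$ of the typical agents $i$.
\item The tail parts of the requests are disjoint sets that avoid the spare pack. The load at $r$ is at most $r$ for all $r\le m_0$. For each cell $(a,a']$ and $n^{0.6}\le u<a'-a$, the load at $a+u$ is at most $a+u/2$.
\item There are at most $n^{0.001}$ distinct requests, each acceptable to at least $n^{0.95}$ agents of $H$. One of them, the {\em hub}, is acceptable to all of $H$ and occurs at least $n^{0.99}/2$ times.
\end{enumerate}
\end{lemma}

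\subsection{Lists and signatures}\label{sec:signature}

Fix a typical agent. Let $b=\lceil n/T^2\rceil$. Cut each of her classes after the last multiple of $b$ that it contains, if any, and from now on call the resulting $O(T)$ intervals her classes. Turn each regular bundle into a {\em regular request} by replacing every item by the last item of its class. The request has the same $w$-value, so it is acceptable. It has $O(T^{2/3})$ distinct elements: at most $T^{2/3}$ with $w>T^{-2/3}$, and $O(T^{2/3})$ others by thinness.

The classes that do not end at a multiple of $b$ contain $O(n/T)$ items. So at least $n/2$ regular requests consist of multiples of $b$. The head has at most $4T^3$ such multiples, which leaves $\exp(O(T^{2/3}\log T))\le n^{0.001}$ possibilities for such a request, over all agents. Hence one of them occurs at least $\lceil n^{0.99}\rceil$ times. Call it her {\em hub}, and set that many copies aside.

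Among the lists that have the same length and the same multiset union as her other regular requests, and use only those requests, take one with the least number $q$ of distinct requests. Distinct subsets of these $q$ requests differ in size or in multiset union. Otherwise we could remove their common part and trade one for the other until some request disappears. By Proposition~\ref{pro:count}, $2^q\le(q+1)\exp(q/2+O(T))$, so $q=O(T)$. Add back the copies of the hub and the exceptional bundles. We call the result {\em her list}. It has $n$ acceptable requests, $O(T)$ distinct regular ones, and load at most $r$ at each $r\le m_0$.

Let $N_\kappa$ be the number of her classes with length in $[T^{7\kappa-2},T^{7\kappa+5})$. We have $\sum N_\kappa=O(T)$, whereas $\sum1/\kappa=\Omega(\log T)$ over the integers $\kappa\in[T^{0.01},T^{0.02}]$. So some $\kappa$ in this range satisfies
\begin{equation}\label{eq:kappa}
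\kappa N_\kappa=O(T/\log T).
\end{equation}
Put $K=T^{7\kappa}$ and $W=T^3K$. Note that $L<K/T^2$.

Her {\em portion} contains $\lfloor z/K\rfloor$ copies of each regular request that occurs $z$ times in her list. Removing $K$ portions from the list leaves $O(TK)$ regular requests, which form her {\em remainder}. A class is {\em minor} if its length is less than $K/T^2$. The minor classes contain $O(K/T)$ items, and no element of the portion. Her {\em marks} are $r_0=0$ and the last items $r_1<\dots<r_d$ of the other classes. The gap between $r_{s-1}$ and $r_s$ is {\em short} if $r_s-r_{s-1}<T^5K$. There are at most $N_\kappa$ short gaps.

Let $F$ and $f$ be the loads of her list and of her portion. Let $\rho_s$ be the number of copies of $r_s$ in the remainder. For $0\le r\le m_0$, let $r_s$ be her last mark with $r_s\le r$. We call $s$ her {\em index} at $r$. Every item up to $r_s$ is accounted for by the $K$ portions, by the remainder, or by being outside the regular bundles. Every element of the list in $(r_s,r]$ is exceptional or lies in a minor class. Therefore
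\begin{equation}\label{eq:loads}
F(r)\le r_s+O(K/T),\qquad Kf(r)=r_s-e_s,
\end{equation}
where $e_s=\rho_1+\dots+\rho_s+O(K/T)$ and $0\le e_s=O(T^2K)$.

The {\em signature} of the agent consists of:
\begin{itemize}
\item her hub, $\kappa$, $d$, and the number of requests in her portion;
\item which gaps are short, their lengths, and their endpoints modulo $W$;
\item the integers $\lfloor100(\rho_1+\dots+\rho_s)/K\rfloor$ for $1\le s\le d$.
\end{itemize}

There are $\exp(O(T))$ signatures. For the first item, note that the portion has $n/K-O(T)$ requests. The second has $2^dT^{O(\kappa N_\kappa)}=\exp(O(T))$ possibilities, by~\eqref{eq:kappa}. In the third, consecutive differences $z_s$ satisfy $0\le z_s\le1+100\rho_s/K$. The remainder has $w$-value $O(TK)$, so $\sum w(r_s)z_s=O(T)$. A class that is not minor meets a regular bundle, so $w(r_s)>0$, and thinness gives $w(r_s)=\Omega(((d+1-s)/T)^2)$. Now apply Proposition~\ref{pro:count} with the weights $\min\{1,((d+1-s)/T)^2\}$, which depend only on $d$.

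\subsection{Choosing the agents and the cells}

The signature does not record where the marks are. The next lemma gives us enough control over their locations.

\begin{lemma}\label{lem:spread}
Suppose that every agent of a set $H_0$ has a sequence of integers $0=b_0\le b_1\le\dots\le b_d$. There is $H\subseteq H_0$ with $|H|\ge400^{-(d+1)}|H_0|$ such that every integer $z$ either occurs in the sequences of at most $|H|/5$ agents of $H$, or is {\em pinned}: for some $s$, all agents of $H$ have $b_s=z$.
\end{lemma}

\begin{proof}
Give a set of indices $0=s_0<\dots<s_q\le d$ the weight $\prod_{k=0}^q100(s_{k+1}-s_k)^2$, where $s_{q+1}=d+1$. Weights lie between 1 and $400^{d+1}$. Choose a set of indices, and a set $H$ of agents that agree on these indices, so as to maximize $|H|$ times the weight. The bound on $|H|$ follows.

If $z$ is not pinned, then by monotonicity it occurs in $H$ only at indices $s$ within a single range $s_k<s<s_{k+1}$. Adding $s$ to the set multiplies the weight by at least $25\min\{s-s_k,s_{k+1}-s\}^2$. By maximality, the fraction of $H$ with $b_s=z$ is at most the reciprocal of this number. These reciprocals sum to at most $\frac2{25}\cdot\frac{\pi^2}6<\frac15$.
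\end{proof}

Let $H_0$ be the set of typical agents with the most common signature. Apply Lemma~\ref{lem:spread} with $b_s=\lfloor r_s/W\rfloor$. This gives $H$, with $|H|\ge n^{0.99}$. We call the intervals $[zW,(z+1)W)$ {\em windows}, and call a window pinned if $z$ is.

Give each head item $r$ a mass: the fraction of $H$ with a class ending at $r$, plus the fraction of all typical agents with a class ending at $r$. Scan the head, and close a cell as soon as its mass exceeds $1/100$, or when the head ends. An agent {\em splits} the cell $(a,a']$ if one of her classes ends strictly between $a$ and $a'$. Each cell is split by at most $1\%$ of $H$ and at most $1\%$ of the typical agents.

The total mass is $O(T)$. For $\eps/4\le x<1$, the head items of price at most $x$ form a final interval of the head. By Lemma~\ref{lem:tail}, each of them is worth at most $4x$ to every typical agent. So this interval has mass $O(T\sqrt x)$, and $O(T\sqrt x)$ cells end in it. This proves property~1 of Lemma~\ref{lem:reference}.

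Let $D$ be a power of two in $[10W,20W]$. For each cell $(a,a']$ and $0\le u<a'-a$, put
\[
\phi(a+u)=\begin{cases}a+u&\text{if }u<D,\\ a+2^{\lfloor\log_2u\rfloor}&\text{if }u\ge D,\end{cases}
\]
and put $\phi(m_0)=m_0$. The map $\phi$ is nondecreasing, satisfies $\phi(r)\le r$, and takes $O(T(D+\log n))\le\exp(T^{0.03})$ values. To {\em round} a request is to apply $\phi$ to its head elements. Rounding lowers no value.

The lists of all agents of $H$ yield only $\exp(O(T^{0.93}))\le n^{0.001}$ distinct rounded requests. Indeed, a regular request has $O(T^{2/3})$ distinct elements, with multiplicities at most $T$. An exceptional one consists of a run of packs and $O(T^{0.9})$ intervals of length at most $L$. The image of an interval, as a multiset, is determined by its size, its least element, and the multiplicity of that element.

Call a rounded request {\em popular} if it arises from the lists of at least $n^{0.95}$ agents of $H$. Call an agent of $H$ {\em ordinary} if all her rounded requests are popular. At most $n^{0.951}$ agents of $H$ are not ordinary.

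\subsection{Mixing the lists}

Let $t=\lfloor0.95K\rfloor=n^{o(1)}$. Draw a {\em host} $h$ and $t$ {\em helpers} from $H$, uniformly and independently. Helpers are counted with repetitions. With probability $1-o(1)$:
\begin{enumerate}
\item[(a)] The host and all helpers are ordinary.
\item[(b)] Each cell is split by at most $t/50$ helpers.
\item[(c)] If a window is not pinned, and it or an adjacent window contains a mark of $h$, then at most $t/4$ helpers have a mark in it.
\end{enumerate}
Here (a) is a union bound, and (b) and (c) follow from Hoeffding's inequality for $O(T)$ events. Fix such an outcome. Remove $t$ portions from the list of $h$, and add one portion of each helper. All these portions have the same size, so the {\em mixed list} has $n$ requests. Let $F^*$ be its load.

Fix $0\le r\le m_0$. For an agent $j\in H$ whose index at $r$ is $s$, write $\sigma_j=r-r_s$ and $e^j=e_s$, in terms of her own marks. By~\eqref{eq:loads},
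\begin{equation}\label{eq:mix}
F^*(r)=F_h(r)+\sum_{\text{helpers }j}\big(f_j(r)-f_h(r)\big),\qquad K\big(f_j(r)-f_h(r)\big)=\sigma_h-\sigma_j+e^h-e^j.
\end{equation}
Since $F_h(r)\le r-\sigma_h+O(K/T)$, this gives
\begin{equation}\label{eq:slack}
F^*(r)\le r-\frac{K-t}K\,\sigma_h-\frac1K\sum_{\text{helpers }j}\sigma_j+O(T^2K).
\end{equation}

\begin{lemma}\label{lem:feasible}
$F^*(r)\le r$.
\end{lemma}

\begin{proof}
If $\sigma_h\ge W$, or if at least half of the helpers have $\sigma_j\ge W$, then~\eqref{eq:slack} suffices. Otherwise $h$ and more than half of the helpers have a mark in $(r-W,r]$. This interval meets at most two windows, and by~(c) one of them is pinned. So there is an $s$ such that $|r_s-r|<2W$ for every agent of $H$.

We claim that all agents $j\in H$ with $\sigma_j<W$ have the same index at $r$. Let $r_{s_1},\dots,r_{s_2}$ be the maximal run of marks that contains $r_s$ and is connected by short gaps. The signature determines $s_1$ and $s_2$. All other marks are at distance at least $T^5K-2W>W$ from $r$, so the index of $j$ is in $[s_1,s_2]$. If $s_1=s_2$, the claim follows. If $s_1<s_2$, then the signature gives $r_s$ modulo $W$, and its window is pinned, so $r_s$ is the same throughout $H$. The signature also gives the lengths of the short gaps. So the entire run is the same throughout $H$, and the claim follows again.

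If a helper $j$ has the same index as $h$, then the signature gives $e^h-e^j\le K/100+O(K/T)\le K/50$. If not, then $\sigma_j\ge W\ge e^h$. In both cases~\eqref{eq:mix} gives
\[
K\big(f_j(r)-f_h(r)\big)\le\sigma_h+K/50.
\]
If $\sigma_h<0.98K$, then $f_j(r)\le f_h(r)$ because loads are integers, and hence $F^*(r)\le F_h(r)\le r$. If $\sigma_h\ge0.98K$, then $F^*(r)\le r-\sigma_h+O(K/T)+0.95(\sigma_h+K/50)\le r$.
\end{proof}

We now finish the proof of Lemma~\ref{lem:reference}. Its list is the mixed list after rounding. Property~3 follows from~(a), since the common hub occurs at least $t\lfloor n^{0.99}/K\rfloor\ge n^{0.99}/2$ times. Only the exceptional bundles of $h$ use the tail.

For the loads, consider a cell $(a,a']$ and $0\le u<a'-a$. At $r=a+u$, a helper who does not split the cell has $\sigma_j\ge u$. By~(b) and~\eqref{eq:slack},
\[
F^*(a+u)\le a+0.08u+W.
\]
Rounding does not change the load at $m_0$, nor at $a+u$ for $u<D$, and at these points Lemma~\ref{lem:feasible} applies. For $u\ge D$, an element that is rounded to at most $a+u$ was smaller than both $a+2u$ and $a'$. So the new load at $a+u$ is at most $a+0.16u+W\le a+u/2$. As $D\le n^{0.6}$, property~2 follows.

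\section{An MMS gap of $O(1/\log n)$}\label{sec:final}

We are ready to prove Theorem~\ref{thm:main}. By Hoeffding's inequality, any polynomial number of sums, each of at most $n$ independent variables in $[0,8T]$, are with high probability all within $n^{0.55}$ of their means. We refer to this as {\em concentration}.

\paragraph{Reference bundles.} Sort the head elements of the requests of Lemma~\ref{lem:reference}, and let the $r$th element {\em occupy} item $r$. By the load bound, no element occupies an item later than itself. With its tail part, each request thus becomes a {\em reference bundle} of no smaller value. Its {\em type} is the request from which it came. In a cell $(a,a']$ and for $u<a'-a$, property~2 gives
\begin{equation}\label{eq:picky}
\#\{\text{elements}\le a+u\text{ that occupy an item of the cell}\}\le\begin{cases}u&\text{always,}\\u/2&\text{if }u\ge n^{0.6}.\end{cases}
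\end{equation}

Each reference bundle is acceptable to a typical agent, so its price is at least $1-T^6/n$. Call it {\em light} if its price is at most~2. A light bundle has at most $8T$ head items. Since $p(M)=n$, at most $T^6$ reference bundles are not light, and the items outside the light ones have total price at most $2T^6$. So all but $8T^7$ head items are in light bundles.

Suppose that an agent values the head at $(1-\eps)n$ or more. The head parts of the light bundles are worth at least $(1-2\eps)n$ to her in total, and at most $8T$ each. Hence at least $\eps n/(8T)$ of them are worth $1-3\eps$ or more. All but $O(Tn^{0.75})$ of these avoid the first $n^{0.75}$ items of every cell. We call those bundles {\em safe} for her.

\paragraph{Setting aside bundles and agents.} Declare each reference bundle {\em kept}, independently, with probability $\gamma=n^{-0.1}$. By concentration we may assume the following. The number $k$ of kept bundles is $\gamma n\pm n^{0.55}$, and at least $n^{0.88}$ of them are hubs. Each agent who values the head at $(1-\eps)n$ or more has at least $n^{0.8}$ safe kept bundles. In each cell $I$, the light bundles that are not kept contain $(1-\gamma)|I|\pm2n^{0.55}$ items.

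For each type $R$ other than the hub, let $k_R$ be the number of kept bundles of this type, and {\em reserve} $k_R+\lceil n^{0.7}\rceil$ agents of $H$ to whom $R$ is acceptable. These numbers sum to at most $k-n^{0.88}+n^{0.001}\lceil n^{0.7}\rceil\le k<n^{0.95}$, so the agents can be chosen distinct. Reserve more agents of $H$ until exactly $k$ are reserved.

\paragraph{Random bundles for the other agents.} The {\em usable} bundles of a typical agent are her regular bundles from Lemma~\ref{lem:simple}. For any other agent $i$, they are the head parts of her clean bundles if $y_i\ge\frac12$, and there are none if $y_i<\frac12$. Usable bundles are acceptable, and have price at most~2 and at most $8T$ items. Agent $i$ has at least $n-u_i$ usable bundles, and they miss at most $u_i$ head items, where $u_i=L+32T^2\Delta_i$. This follows from Lemma~\ref{lem:simple}, from~\eqref{eq:markov}, or from $\Delta_i>n/2$, in the three respective cases. The average of the $u_i$ is $n^{o(1)}$.

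Each of the $n-k$ unreserved agents independently draws each of her usable bundles with probability $1/n$, and draws nothing with the remaining probability. A drawn item is {\em rigid} if the agent $i$ who drew it is not typical, or if $w_i$ is not constant on its cell. Drawn items are counted with multiplicity. By concentration we may assume that:
\begin{itemize}
\item In each cell $I$, the number of drawn items is $(1-k/n)|I|\pm2n^{0.55}$.
\item For each $u$, at most $u/50+n^{0.55}$ rigid items are drawn among the first $u$ items of a cell.
\item Only $O(Tn^{0.6})$ agents draw nothing, or draw a bundle that meets the first $n^{0.6}$ items of some cell.
\end{itemize}
The unreserved agents who are not counted in the last item are {\em active}.

\paragraph{Exchanging blocks.} The {\em profile} of a bundle is the vector with a first coordinate $z_0=1$ and, for each cell $I$, a coordinate $z_I$ that counts its items in $I$. Take the profiles of the bundles of the active agents, and the negated profiles of the light reference bundles that are not kept. By the estimates above and $|I|\le4nT$, every coordinate of their sum has absolute value at most $n^{0.6+o(1)}$. Add at most $n^{0.6+o(1)}$ signed unit vectors to make the sum zero.

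In the norm $|z_0|+\sum_Ix_I|z_I|$, all these vectors have norm at most~3, and the dimension is $O(T)$. By the Steinitz lemma, every zero-sum subfamily can be ordered so that its partial sums have norm $O(T)$. By Proposition~\ref{pro:count}, there are at most $E=\exp(O(T))\le n^{0.001}$ integer vectors of such norm. A zero-sum subfamily with more than $E$ members thus has two equal proper partial sums, and splits into two nonempty zero-sum subfamilies. So all the vectors can be partitioned into zero-sum {\em blocks} of size at most $E$.

For every block that contains none of the added unit vectors, cancel its reference bundles and {\em confirm} the draws of its agents. This preserves the number of bundles, and the number of items claimed in each cell. At most $n^{0.7}$ unreserved agents are not confirmed. Call them {\em leftover}. Their number equals the number of reference bundles that are neither kept nor canceled.

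\paragraph{Leftover and reserved agents.} A leftover agent who values the head at less than $(1-\eps)n$ values the tail at more than $\eps n$. She therefore values the spare pack at $\eps n/T^9-1\ge2n^{0.7}$ or more. All such agents are served from the spare pack by bag filling. The other leftover agents are assigned distinct safe kept bundles.

At least $k$ reference bundles are still neither canceled nor assigned. At most $k_R+n^{0.7}$ of them have a given type $R$ other than the hub, and we assign all of these to agents reserved for $R$. The number of reserved agents that remain is then at most the number of hubs that remain. These agents belong to $H$, and we assign a hub to each.

\paragraph{Handing out the items.} Reserved agents receive the tail parts of their bundles. For the head, each item in a confirmed or assigned bundle creates a demand for one item of the same cell $(a,a']$, no later than the following {\em deadline}:
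\begin{itemize}
\item For a confirmed agent, the deadline is the drawn item if it is rigid, and $a'$ otherwise.
\item For a leftover agent, it is the item itself.
\item For a reserved agent, it is the element of the request that occupies the item, or $a'$ if $a'$ is smaller.
\end{itemize}
If all deadlines are met, every agent gets an acceptable bundle. (For a confirmed typical agent $i$, this is because the $w_i$-value does not decrease.)

A cell has at most $a'-a$ demands. For $u<a'-a$, consider those with deadline at most $a+u$. If $u\le n^{0.6}$, they all belong to reserved agents, and by~\eqref{eq:picky} there are at most $u$ of them. If $u>n^{0.6}$, reserved agents contribute at most $u/2$, and confirmed agents at most $u/50+n^{0.55}\le u/4$. Leftover agents contribute only if $u>n^{0.75}$, and then at most $8Tn^{0.7}\le u/4$. So the total is always at most $u$, and serving the demands of each cell in order of their deadlines meets all of them.

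Items that remain are given out arbitrarily. Every agent gets value at least $1-40\eps=1-O(1/\log n)$, which proves Theorem~\ref{thm:main}.\qed

\section{Extension to chores}\label{sec:chores}

For chores, all items must be allocated, and the MMS of an agent is the minimum over partitions into $n$ bundles of the largest cost of a bundle. We have no analogue of Lemma~\ref{lem:simple} in this setting. We use ordinary geometric rounding in its place, and this is the source of the factor $(\log\log n)^2$.

\begin{proof}[Proof of Theorem~\ref{thm:chores}]
Let $\eps=(\ln\ln n)^2/(c\ln n)$ for a small constant $c$, and let $n$ be large. An agent whose MMS is~0 can take all chores, so scale every MMS to~1. The reduction to ordered instances holds for chores as well~\cite{HL21}.

All but the $\lceil n/\eps\rceil$ costliest chores cost at most $\eps$ to everyone. Deal them into $\lceil n/\eps\rceil$ packs, of cost at most $2\eps$ each. Each agent can distribute these packs greedily in place of the original chores, raising the cost of each bundle by at most $2\eps$. Regard the packs as chores and sort again, so that $m\le3n/\eps$. Next, each agent $i$ spreads her chores of cost below $\eps^2$ evenly over her bundles, and rounds all costs up to the form $\eps^2(1+\eps)^z$ with integer $z\ge0$. Call the rounded cost $w_i$. It takes at most $d_0=O(\eps^{-1}\log\eps^{-1})$ values. Each of her bundles has $w_i$-cost at most $1+8\eps$, and so has at most $T:=\lceil2/\eps^2\rceil$ chores. For small $c$, each bound of the form $T^{O(d_0)}$ below is at most $n^{0.001}$.

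Number the chores from cheapest to costliest, so that replacing an item by an earlier one again does no harm. Call a request acceptable to $i$ if its $w_i$-cost is at most $1+10\eps$. Run Sections~\ref{sec:popular} and~\ref{sec:final} with the new $T$. All chores are in the head, all agents are typical, all their bundles are regular, all reference bundles are light, and $L=u_i=0$. There are $O(d_0)$ classes per agent and $O(d_0)$ cells, and we give each cell weight $1/T$. Prices, thinness and the direction of preferences play no further role except at the following points.

\begin{enumerate}
\item {\em Counting.} There are $T^{O(d_0)}$ possible hubs. The number $q$ of distinct requests in Section~\ref{sec:signature} satisfies $2^q\le(q+1)(qT+1)^{O(d_0)}$, so $q=O(d_0\log T)=O(T)$. We take $\kappa=1$ and drop~\eqref{eq:kappa}. Apart from the hub, a signature has $O(d_0)$ entries with $T^{O(1)}$ possibilities each. Lemma~\ref{lem:spread} loses a factor $\exp(O(d_0))$. The map $\phi$ takes $T^{O(1)}$ values, so there are $T^{O(d_0)}$ rounded requests. Likewise, $E=T^{O(d_0)}$.

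\item {\em Covering all chores.} Add to the signature the number $f(m)$ of elements in the portion. By~\eqref{eq:loads} it equals $m/K-O(T^2)$, so it has $O(T^2)$ possible values. The mixed list now has exactly $m$ elements, and the reference bundles partition the chores.

\item {\em Safe bundles.} For each agent $i$, the reference bundles have average $w_i$-cost at most $1+8\eps$. By Markov's inequality, at least $\eps n$ of them are acceptable to her. Those that avoid the first $n^{0.75}$ items of every cell serve as her safe bundles. So every leftover agent is assigned a safe kept bundle, and no spare pack is needed.
\end{enumerate}

Exactly $k$ reference bundles then remain for the $k$ reserved agents. Every cell therefore has exactly as many demands as items, and all chores are allocated. Each agent has cost at most $1+10\eps$.
\end{proof}

\section{Discussion}

We made no attempt to optimize the constant $C$, and the proof gives a very large one. Theorem~\ref{thm:main} therefore says nothing new for small $n$. It remains open where $\sup_n\delta_n$ lies between $\frac1{21}$~\cite{EG26a} and $\frac29$~\cite{HZ25}, and whether $\delta_n\log n$ converges.

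For chores our bound is not tight: the gap lies between $\Omega(1/\log n)$ and $O((\log\log n)^2/\log n)$. The argument for goods relies on Lemma~\ref{lem:tail}, by which an item of nonnegligible value has a nonnegligible price. A chore of considerable cost may have price zero, and so another argument is needed to remove the last factor.

\end{document}
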